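\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\sY}{{\mathcal Y}}
\newcommand{\NS}{{\rm NS}}
\newcommand{\MW}{{\rm MW}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Fat}{{\rm Fat}}
\newcommand{\SO}{{\rm SO}}
\DeclareMathOperator{\supp}{supp}

\title[Dense orbits and supports of currents]{K3 surface entropy, dense orbits and supports of currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a K3 surface automorphism of positive entropy either has a rotation domain or is topologically mixing, and that its two Green currents always have the same support. We also prove that, on every K3 surface, the closed positive currents in almost every isotropic nef class have full support. Along the way, we obtain full support for all Liouvillian classes, which answers a question of Filip and Tosatti.
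\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $f$ be an automorphism of a compact K\"ahler surface $X$ with topological entropy $\log\lambda>0$. Its {\it Fatou set} $\Fat(f)$ is the largest open set on which the iterates $f^n$ ($n\in\Z$) form a normal family. A {\it rotation domain} is a nonempty connected open set on which some $f^m$ ($m\ge1$) generates a relatively compact group of automorphisms. We say $f$ is {\it topologically mixing} if, for any nonempty open sets $U$ and $V$, the set $f^n(U)$ meets $V$ for all large $n$. The {\it Green currents} of $f$ are closed positive $(1,1)$-currents $T^+$, $T^-$ with $f^*T^\pm=\lambda^{\pm1}T^\pm$, and $T^+\wedge T^-$ is the measure of maximal entropy (\cite{Ca01}, \cite{DS05}). See \cite{Hu16} for K3 surfaces and \cite{Ca14} for their dynamics.

The projective K3 surfaces which carry an automorphism of positive entropy have been determined in terms of their N\'eron-Severi lattices by Yu \cite{Yu22} and Brandhorst-Mezzedimi \cite{BM22}. Our aim is to understand on how much of the surface such an automorphism is chaotic. Kummer examples, which come from linear maps of tori, are topologically mixing. McMullen \cite{Mc02} found Siegel disks on non-projective K3 surfaces and asked whether the Fatou set can be nonempty in the projective case (see also \cite[Questions 3.4]{Ca18}). Tosatti \cite[Conjecture 7.3]{To21} conjectured that in the projective case $T^+\wedge T^-$, and hence each of $T^\pm$, has full support.

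The later results have been counterexamples to full support. Filip-Tosatti placed the Green currents in a family of canonical currents indexed by isotropic nef classes \cite{FT23}, and showed that some of these currents vanish on an open set \cite{FT24}. Recently Cao \cite{Cao26} constructed rotation domains on projective K3 surfaces. This answers McMullen's question, disproves Tosatti's conjecture, and gives automorphisms without a dense orbit. It remains to ask whether anything other than a rotation domain can prevent dense orbits, and whether full support is at least typical. We answer both questions.

\begin{theorem}\label{main1}
Let $f$ be an automorphism of positive entropy of a K3 surface $X$, and let $E$ be the union of its periodic curves. Then
$$
\supp T^+=\supp T^- \qquad\text{and}\qquad \Fat(f)\setminus E=X\setminus(E\cup\supp T^+).
$$
\end{theorem}

The description of the Fatou set by the {\it union} of the two supports is due to Dinh-Sibony and Moncet (\cite{DS05}, \cite{Mo13}, \cite[Section 7]{Ca14}). The new point is that the supports are equal. This leads to the following dichotomy.

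\begin{theorem}\label{main2}
Let $f$ be an automorphism of positive entropy of a K3 surface $X$. Then the following statements are equivalent:
\begin{enumerate}
\item $\Fat(f)$ is empty;
\item $f$ has no rotation domain;
\item $\supp T^+=X$;
\item $f$ is topologically mixing;
\item $f$ has a dense orbit;
\item every continuous $f$-invariant function is constant.
\end{enumerate}
\end{theorem}

Here $X$ need not be projective. In fact, we prove both theorems for every positive entropy automorphism of a compact K\"ahler surface which preserves a smooth volume form. In particular, they hold for Enriques surfaces.

Now let $X$ be any K3 surface with a K\"ahler class $\kappa$. The isotropic rays on the boundary of the positive cone are parametrized by the $18$-dimensional sphere
$$
S_X:=\{\eta\in H^{1,1}(X,\R)\;|\;\eta^2=0,\ (\eta,\kappa)=1\}.
$$
A nonzero isotropic nef class {\it has a gap} if it contains a closed positive current whose support is not $X$. The class of a genus one fibration has a gap, and so do the classes in the examples above. Such classes are exceptional.

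\begin{theorem}\label{main3}
For every K3 surface $X$, the nef classes in $S_X$ which have a gap form a meagre set of Lebesgue measure zero.
\end{theorem}

If $X$ is projective with Picard number $\rho(X)\le19$, then the nef classes fill a subset of $S_X$ with nonempty interior. If $X$ has no $(-2)$-curve, they fill $S_X$. For algebraic classes we have an explicit criterion. Let $X$ be projective, and let $\eta\in\NS(X)_\R$ be an isotropic nef class which is not a multiple of a rational class. We call $\eta$ {\it Liouvillian} if
$$
\inf_e\;(e,\eta)(e,\kappa)=0,
$$
where $e$ runs over the fiber classes of genus one fibrations. This means that the geodesic ray towards $\eta$ goes arbitrarily deep into the cusps of $\Aut(X)$, at any rate whatsoever.

\begin{theorem}\label{main4}
On a projective K3 surface, every closed positive current in a Liouvillian class has full support.
\end{theorem}

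Whether the canonical currents of Liouvillian classes have full support was asked in \cite[remark on Zassenhausian points]{FT24}. Theorem \ref{main4} allows $(-2)$-curves and assumes nothing about the potentials of the current.

Next we explain the idea of the proofs. All four theorems come from one compactness statement (Theorem \ref{thm:normal}). If a current vanishes on a ball, then volume preserving isomorphisms which renormalize its class have graphs of locally bounded volume over that ball. So they converge off an analytic subset, and the limit is an open map. For the iterates of $f$, this transfers a gap from $T^+$ to $T^-$. The role of the volume is similar to its role for conservative H\'enon maps in \cite{FM89}. For a Liouvillian class, we renormalize at the two ends of a cusp excursion and obtain a convergent sequence of Mordell-Weil translations, which is impossible. For Theorem \ref{main3}, we move a gap from $X$ to a K3 surface of Picard number $20$. This use of Ratner's theorem and the Torelli theorem follows Verbitsky \cite{Ve15}. Related ideas were applied to uniqueness of currents in \cite{SSV23}.

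We end the Introduction with two problems which we do not solve. First, we give no non-Kummer automorphism satisfying the conditions of Theorem \ref{main2}. The classes of Green currents on $X$ are countable up to scaling and are not Liouvillian, so Theorems \ref{main3} and \ref{main4} do not apply to them. Second, we do not know whether the support of $T^+\wedge T^-$ always equals that of $T^\pm$.

\section{Currents and genus one fibrations}\label{sec:prelim}

In this section, we state the facts on currents which we use and prove three lemmas on Mordell-Weil groups. All closed positive currents have bidegree $(1,1)$. A K\"ahler form and its class are denoted by the same letter.

\subsection*{Cones and Green currents}
Let $(X,\kappa)$ be a compact K\"ahler surface. The cone of classes of closed positive currents is dual to the K\"ahler cone (\cite[Theorem 4.1]{Bo04}). In particular, every $\alpha\in H^{1,1}(X,\R)$ with $\alpha^2>0$ and $(\alpha,\kappa)>0$ contains a closed positive current. If $\alpha$ is also nef, then it contains a closed current $\Theta\ge\varepsilon\kappa$, for some $\varepsilon>0$, which is smooth outside the curves orthogonal to $\alpha$ (\cite[Theorem 1.1]{CT15}, \cite[Theorem 3.17]{Bo04}).

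\begin{theorem}[{\cite{Ca01}, \cite{DS05}, see \cite[Section 5]{Ca14}}]\label{thm:green}
Let $f\in\Aut(X)$ have entropy $\log\lambda>0$. There are closed positive currents $T^\pm$ with continuous local potentials and isotropic nef classes such that $f^*T^\pm=\lambda^{\pm1}T^\pm$ and $([T^+],[T^-])=1$. Each is the only closed positive current in its class. For every smooth closed $(1,1)$-form $\theta$,
\begin{equation}\label{eq:green}
\lambda^{-n}(f^{\pm n})^*\theta\longrightarrow([\theta],[T^\mp])\,T^\pm\qquad(n\to+\infty).
\end{equation}
\end{theorem}

Since their potentials are continuous, $T^\pm$ give no mass to proper analytic subsets of open sets. A periodic curve is orthogonal to $[T^+]$ and $[T^-]$. Conversely, the irreducible curves orthogonal to both classes are permuted by $f$, and they are finite in number by the Hodge index theorem. Thus, the union $E$ of the periodic curves is the union of the curves orthogonal to $[T^+]+[T^-]$.

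\subsection*{Mordell-Weil groups}
For the rest of this section, $X$ is a projective K3 surface. Let $\pi:X\to\mathbb P^1$ be a genus one fibration with fiber class $e$ and generic fiber $C$. Let $R\subset e^\perp\subset\NS(X)_\R$ be the span of the components of fibers. The group $\MW(e):={\rm Pic}^0(C)$ is finitely generated, and $\MW(e)\otimes\R=e^\perp/R$. Translation by $\sigma\in\MW(e)$ is a birational map of $X$, hence an automorphism $\tau_\sigma$, and
\begin{equation}\label{eq:translation}
(\tau_\sigma)_*x\equiv x+(x,e)\sigma \pmod R\qquad(x\in\NS(X)_\R).
\end{equation}
We identify $\sigma$ with $\tau_\sigma$. There are only finitely many classes $e$ modulo $\Aut(X)$ (\cite{St85}).

\begin{lemma}\label{lem:cocompact}
For each $c>1$ there is a compact set $K\subset\NS(X)_\R$ with the following property. If $x\in\NS(X)_\R$ is nef, $x^2=1$ and $c^{-1}\le(x,e)\le c$, then $\tau_*x\in K$ for some $\tau\in\MW(e)$.
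\end{lemma}

\begin{proof}
Fix $k\in\NS(X)_\R$ with $(k,e)=1$, and write $x=(x,e)(k+y)$ with $y\in e^\perp$. By \eqref{eq:translation}, we may assume that $y$ is bounded modulo $R$. For a component $D$ of a fiber we have $0\le(x,D)\le(x,e)$, so $(y,D)$ is bounded. Since $e^\perp/\R e$ is negative definite, $y$ is bounded modulo $\R e$. Then $x^2=1$ bounds the coefficient of $e$.
\end{proof}

\begin{lemma}\label{lem:translations}
If a sequence in $\MW(e)$ converges uniformly on a nonempty open subset of $X$, then it takes only finitely many values.
\end{lemma}

\begin{proof}
Let $B^\circ\subsetneq\mathbb P^1$ be a nonempty Zariski open set over which $\pi$ is smooth, and let $X^\circ:=\pi^{-1}(B^\circ)$. Each $\sigma\in\MW(e)$ is a holomorphic section of the relative Jacobian over $B^\circ$. We view the latter as the flat bundle of real tori $H^1(X_b,\R)/H^1(X_b,\Z)$. Differentiating local lifts of $\sigma$ gives a closed real analytic $1$-form $d\sigma$ on $B^\circ$ with values in $R^1\pi_*\R$. It is additive in $\sigma$, so $dx$ is defined for all $x\in e^\perp/R$.

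Since $H^2(B^\circ,\R)=0$, the Leray spectral sequence embeds $H^1(B^\circ,R^1\pi_*\R)$ in $H^2(X^\circ,\R)$. The class of $dx$ is then $\pm x|_{X^\circ}$, by the classical formula for the cohomology class of a normal function. If $dx$ vanishes on a disk, then it vanishes on $B^\circ$. So $x|_{X^\circ}=0$, which means that $x\in R$. Therefore $\sup_\Delta|dx|$ is a norm on $e^\perp/R$ for every disk $\Delta\Subset B^\circ$.

Suppose $\tau_{\sigma_n}$ converges uniformly on an open set. Choose a local holomorphic section $s$ of $\pi|_{X^\circ}$ with image in that set. Then the holomorphic sections $\sigma_n(b)=\tau_{\sigma_n}(s(b))-s(b)$ converge, so $d\sigma_n$ is bounded on a smaller disk. Thus, $\sigma_n$ is bounded in $\MW(e)\otimes\R$.
\end{proof}

\begin{lemma}\label{lem:exist}
If $\rho(X)=20$, then $X$ has a Liouvillian class.
\end{lemma}

\begin{proof}
Let $P\subset S_X$ consist of the normalized classes $e$ with infinite $\MW(e)$. This set is nonempty by \cite{SI77}. By \cite[Theorem 1.6]{Og07} (see also \cite{Yu22}), $X$ has an automorphism of positive entropy. It preserves $P$ and fixes no rational isotropic ray, so $|P|\ge2$. Let $e\ne e'$ be fiber classes representing points of $P$, and let $\tau\in\MW(e)$ have infinite order. Then $\tau_*$ is parabolic, so the rays of $\tau^n_*e'$ converge to the ray of $e$. Hence $\overline P$ is a compact set of nef classes without isolated points.

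For each $m\ge1$, the set of $\eta\in\overline P$ with $(e,\eta)(e,\kappa)<1/m$ for some fiber class $e$ is open and contains $P$. By Baire's theorem, the intersection of these sets contains a point outside the countable set of rational rays.
\end{proof}

\section{Gaps and normal families}\label{sec:normal}

In this section, we prove the compactness statement on which the paper rests. Let $\sY\to D$ be a smooth proper family of complex surfaces over a ball, with K\"ahler central fiber $Y$. Let $Y_n$ be the fibers over a sequence tending to the center. The case $\sY=Y_n=Y$ is allowed. We compare forms, currents and classes on different fibers by a smooth trivialization. Let $v_n$ be smooth volume forms on $Y_n$ which converge uniformly to a smooth volume form $v$ on $Y$.

\begin{theorem}\label{thm:normal}
Let $(X,\kappa)$ be a compact K\"ahler surface with a smooth volume form $v_X$, and let $B\subset X$ be an open ball. Let $g_n:X\to Y_n$ be isomorphisms with $g_n^*v_n=v_X$. Suppose there are closed positive currents $\Theta_n$ on $X$ such that
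\begin{enumerate}
\item the masses $\int_B\Theta_n\wedge\kappa$ are bounded;
\item the classes $\alpha_n:=(g_n)_*[\Theta_n]$ converge to a class $\alpha$ with $\alpha^2>0$.
\end{enumerate}
Then there is a proper analytic subset $A\subset B$ such that a subsequence of $g_n$ converges, locally uniformly on $B\setminus A$, to a local biholomorphism $h:B\setminus A\to Y$.
\end{theorem}

\begin{proof}
Choose K\"ahler forms $\kappa_n$ on $Y_n$ converging smoothly to a K\"ahler form on $Y$. By (2), there is $c>0$ such that $\alpha_n-c\kappa_n$ lies in the positive cone of $Y_n$ for all large $n$. So this class contains a closed positive current $S_n$. By the $dd^c$-lemma,
\begin{equation}\label{eq:potential}
(g_n)_*\Theta_n-c\kappa_n-S_n=dd^c\psi_n,\qquad \int_{Y_n}\psi_n\,\kappa_n^2=0,
\end{equation}
for some $\psi_n\in L^1(Y_n)$. The measure $dd^c\psi_n\wedge\kappa_n$ has total variation at most $2(\alpha_n,\kappa_n)$, which is bounded. The Green operators of the convergent metrics $\kappa_n$ are uniformly bounded from measures to $L^1$. Since $g_n^*v_n=v_X$, it follows that
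$$
\int_X|\psi_n\circ g_n|\,v_X=\int_{Y_n}|\psi_n|\,v_n
$$
is bounded.

Let $0\le\chi\le1$ be a smooth function with compact support in $B$. Pulling back \eqref{eq:potential} and using $S_n\ge0$, we get
$$
c\int\chi\,g_n^*\kappa_n\wedge\kappa\;\le\;\int_B\Theta_n\wedge\kappa-\int(\psi_n\circ g_n)\,dd^c\chi\wedge\kappa .
$$
The right hand side is bounded, and so is $\int_Xg_n^*\kappa_n^2$. Hence $\int\chi\,(\kappa+g_n^*\kappa_n)^2$ is bounded. In other words, the graphs of $g_n|_B$ have locally bounded volume in $B\times\sY$. By Bishop's theorem \cite{Bi64}, a subsequence of the graphs converges, in the Hausdorff sense on compact sets, to an analytic set $Z\subset B\times Y$ of pure dimension $2$.

The projection $Z\to B$ is proper. Thus, the set $A$ of points $x$ whose fiber $Z_x$ has positive dimension is analytic, and $A\ne B$ because $\dim Z=2$. Let $x\in B\setminus A$. Choose a finite disjoint union $W\subset\sY$ of coordinate balls containing $Z_x$. By convergence of the graphs, $g_n$ maps a fixed neighborhood of $x$ into $W$ for all large $n$. By Montel's theorem, a further subsequence converges on $B\setminus A$ to a holomorphic map $h$. Finally $h^*v=v_X$, so $h$ is a local biholomorphism.
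\end{proof}

We will also use the following consequence of the inverse function theorem. For $x\in B\setminus A$, work in a chart at $h(x)$ in which $\sY\to D$ is a product. Along the subsequence, $g_n(B)$ eventually contains a fixed neighborhood of $h(x)$, on which $g_n^{-1}$ converges to the local inverse of $h$ at $x$.

On a K3 surface we always use the volume form $\omega\wedge\overline\omega$ of total mass $1$, where $\omega$ is a holomorphic $2$-form. It varies continuously in families and is preserved by every isomorphism.

\section{Proof of Theorems \ref{main1} and \ref{main2}}\label{sec:automorphisms}

In this section, $(X,\kappa)$ is a compact K\"ahler surface, and $f$ is an automorphism of positive entropy which preserves a smooth volume form.

\subsection*{Equality of the supports}
Let $B$ be a ball disjoint from $\supp T^+$. We apply Theorem \ref{thm:normal} to
$$
g_n:=f^n,\qquad \Theta_n:=\lambda^nT^++\lambda^{-n}T^-.
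$$
The mass of $\Theta_n$ on $B$ tends to $0$, and $(g_n)_*\Theta_n=T^++T^-$ has a class of square $2$. So $f^{n_k}\to h$ on $B\setminus A$ for some sequence $n_k\to\infty$. We may assume that $m_k:=n_{k+1}-n_k\to\infty$. Then
$$
f^{-m_k}=f^{-n_{k+1}}\circ f^{n_k}\longrightarrow{\rm id}
$$
locally uniformly on $B\setminus A$. Hence the forms $(f^{-m_k})^*\kappa$ are locally bounded there, and $T^-=0$ on $B\setminus A$ by \eqref{eq:green}. Since $T^-$ gives no mass to $A$, it vanishes on $B$. Thus, $\supp T^-\subset\supp T^+$. Replacing $f$ by $f^{-1}$ gives equality. We set
$$
J:=\supp T^+=\supp T^-,\qquad \Omega:=X\setminus(J\cup E).
$$

\subsection*{The Fatou set}
By \eqref{eq:green} and the Cauchy estimates, $\Fat(f)$ is disjoint from $J$. So the next lemma completes the proof of Theorem \ref{main1}. It is essentially known (\cite{DS05}, \cite{Mo13}), and we include a proof which covers the non-projective case.

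\begin{lemma}\label{lem:rotation}
Every component of $\Omega$ is a rotation domain. In particular, $\Omega\subset\Fat(f)$.
\end{lemma}

\begin{proof}
By Section \ref{sec:prelim}, there is a current $T^++T^-+dd^c\varphi\ge\varepsilon\kappa$ which is smooth outside $E$. The function $\varphi$ is bounded above, since $T^\pm$ have continuous potentials. So $e^\varphi$ is a bounded smooth strictly plurisubharmonic function on $\Omega$. A manifold with such a function is Kobayashi hyperbolic (\cite{Si81}).

Let $\Omega_0$ be a component of $\Omega$. Since the volume is finite and invariant, some $f^m$ ($m\ge1$) preserves $\Omega_0$. By hyperbolicity, $\Aut(\Omega_0)$ is a Lie group acting properly (\cite[Section 5.4]{Ko98}). The closure of a cyclic subgroup of a Lie group is either compact or infinite and discrete. For the subgroup generated by $f^m$, the second case contradicts Poincar\'e recurrence.
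\end{proof}

\subsection*{Mixing}
The next argument is adapted from Bedford-Smillie \cite{BS92} (cf. \cite{Ca01}).

\begin{lemma}\label{lem:mixing}
If two open sets $U$ and $V$ meet $J$, then $f^n(U)\cap V\neq\emptyset$ for all large $n$.
\end{lemma}

\begin{proof}
Choose a smooth function $\chi\ge0$ supported in $V$ with $c:=\int\chi\,\kappa\wedge T^->0$. The positive forms $S_n:=\lambda^{-n}(f^n)^*(\chi\kappa)$ have bounded mass. For a smooth $1$-form $\beta$, the Cauchy-Schwarz inequality gives
$$
\Big|\int dS_n\wedge\beta\Big|\le C\lambda^{-n}\Big(\int(f^n)^*\kappa^2\Big)^{1/2}\Big(\int(f^n)^*\kappa\wedge\kappa\Big)^{1/2}=O(\lambda^{-n/2}).
$$
So every limit $S$ of a subsequence is closed and positive. For a smooth closed $(1,1)$-form $\theta$, we have by \eqref{eq:green}
$$
\int S_n\wedge\theta=\int\chi\,\kappa\wedge\lambda^{-n}(f^{-n})^*\theta\longrightarrow c\,([\theta],[T^+]).
$$
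Thus, $[S]=c[T^+]$, and $S=cT^+$ by uniqueness. Hence $S_n\to cT^+$. Since $U$ meets $\supp T^+$, it meets $\supp S_n\subset f^{-n}(V)$ for all large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Clearly (1) implies (2). If (2) holds, then $\Omega$ is empty by Lemma \ref{lem:rotation}, and (3) follows because $E$ is nowhere dense. By Lemma \ref{lem:mixing}, (3) implies (4). By Baire's theorem (4) implies (5), and (5) implies (6).

Suppose (1) fails. Then $\Omega$ is nonempty. Let $\Omega_0$ and $m$ be as in the proof of Lemma \ref{lem:rotation}. Average a nonzero continuous function $\chi\ge0$ with compact support in $\Omega_0$ over the closure of $\langle f^m\rangle$. The result $u$ has compact support in $\Omega_0$, and we extend it by zero. Then $\sum_{i=0}^{m-1}u\circ f^i$ is continuous, invariant, nonzero, and vanishes on $J\ne\emptyset$. So (6) fails.
\end{proof}

\section{Proof of Theorems \ref{main3} and \ref{main4}}\label{sec:support}

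In this section, $X$ is a K3 surface and $\kappa$ is a K\"ahler form with $\kappa^2=1$ in cohomology. The statements do not depend on the choice of $\kappa$.

\subsection*{Liouvillian classes}
We first prove Theorem \ref{main4}. Take $\kappa$ with class in $\NS(X)_\R$. Let $\eta\in S_X$ be Liouvillian, and suppose that a closed positive current $T$ in $\eta$ vanishes on a ball $B$. For $t\ge0$, put
$$
\Theta(t):=\frac{\kappa+tT}{\sqrt{1+2t}},\qquad x(t):=[\Theta(t)].
$$
The class $x(t)$ is nef, $x(t)^2=1$, and $\Theta(t)\le\kappa$ on $B$.

Choose fiber classes $e_n$ such that $p_n:=(e_n,\kappa)$ and $q_n:=(e_n,\eta)$ satisfy $p_nq_n\to0$. We have $q_n>0$ because $\eta$ is irrational. The numbers $p_n$ are bounded away from $0$, so $q_n\to0$. Set $x_n:=x(p_n^2)$ and $y_n:=x(q_n^{-2})$. Then
$$
(x_n,e_n)=\frac{p_n(1+p_nq_n)}{\sqrt{1+2p_n^2}},\qquad (y_n,e_n)=\frac{1+p_nq_n}{\sqrt{2+q_n^2}}
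$$
stay in a compact subset of $(0,\infty)$, while
\begin{equation}\label{eq:far}
(x_n,y_n)=\frac{1+p_n^2+q_n^{-2}}{\sqrt{(1+2p_n^2)(1+2q_n^{-2})}}\longrightarrow\infty .
\end{equation}

After passing to a subsequence, there are $h_n\in\Aut(X)$ such that $(h_n)_*e_n=e$ is constant. By Lemma \ref{lem:cocompact}, there are $a_n,b_n\in\MW(e)\,h_n$ such that $(a_n)_*x_n$ and $(b_n)_*y_n$ are bounded. We may assume that both sequences converge, and their limits have square $1$. Apply Theorem \ref{thm:normal} to $a_n$, $\Theta(p_n^2)$ and then to $b_n$, $\Theta(q_n^{-2})$. Along a subsequence, $a_n$ and $b_n$ converge to local biholomorphisms on a common nonempty open set. Hence
$$
\tau_n:=b_n\circ a_n^{-1}\in\MW(e)
$$
converges uniformly on a nonempty open set. By Lemma \ref{lem:translations}, $\tau_n$ takes finitely many values. Therefore
$$
(x_n,y_n)=\big((\tau_n)_*(a_n)_*x_n,\ (b_n)_*y_n\big)
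$$
is bounded, which contradicts \eqref{eq:far}. This proves Theorem \ref{main4}.

\subsection*{Orbit closures}
Now let $X$ be arbitrary. Put $\Lambda:=H^2(X,\Z)$, and let $\Pi\subset\Lambda_\R$ be the positive plane spanned by the real and imaginary parts of $\omega$. Write $\SO^0$ for the identity component of the orthogonal group, and set
$$
G:=\SO^0(\Lambda_\R),\qquad \Gamma:=G\cap{\rm O}(\Lambda),\qquad H:=\SO^0(\Pi^\perp)\cong\SO^0(1,19).
$$
By Ratner's theorem \cite{Ra91}, the closure of $\Gamma H$ in $G$ is $\Gamma L$, where $L\supset H$ is a closed connected subgroup in which $\Gamma\cap L$ is a lattice.

\begin{lemma}[cf. {\cite{Ve15}}]\label{lem:rational}
There is $\ell\in L$ such that the plane $\ell\Pi$ is rational.
\end{lemma}

\begin{proof}
As an $H$-module,
$$
\mathfrak{so}(\Lambda_\R)=\mathfrak{so}(\Pi^\perp)\oplus(\Pi\otimes\Pi^\perp)\oplus\mathfrak{so}(\Pi),
$$
and $\Pi^\perp$ is absolutely irreducible. Hence $L=\SO^0(W^\perp)$ for a subspace $W\subset\Pi$, or $L=H\times\SO(\Pi)$. In the second case put $W:=\Pi$. By the Borel density theorem, the commutator subgroup of $\Gamma\cap L$ is Zariski dense in $\SO(W^\perp)$. Its fixed space is therefore $W$, and so $W$ is rational. The group $\SO^0(W^\perp)\subset L$ is transitive on the positive planes containing $W$, and some of these planes are rational.
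\end{proof}

Fix $\eta_0\in S_X$. Let $a_s\in H$ ($s\in\R$) be the translations along the geodesic from $\kappa$ to $\eta_0$, so that
$$
a_s\eta_0=e^s\eta_0,\qquad a_s\kappa=e^{-s}\kappa+\sinh(s)\,\eta_0.
$$
Let $K\subset H$ be the stabilizer of $\kappa$.

\begin{lemma}\label{lem:dense}
Let $Z\subset S_X$ be a closed set of positive measure, and let $\ell\in L$. Then there are $\gamma_n\in\Gamma$, $k_n\in K$ and $s_n\to+\infty$ such that $k_n\eta_0\in Z$ and $\gamma_nk_na_{s_n}\to\ell$.
\end{lemma}

\begin{proof}
Let $U:=\{u\in H\;|\;a_sua_{-s}\to1\text{ as }s\to+\infty\}$, and let $N$ be the opposite horospherical subgroup, which fixes $\eta_0$. The group $H$ is simple and has dense image in $(\Gamma\cap L)\backslash L$. In this situation, Shah's theorem \cite[Theorem 1.4]{Sh96} says that the images of any absolutely continuous probability measure on $U$ under $u\mapsto(\Gamma\cap L)\,ua_n$ converge to the $L$-invariant probability measure as $n\to+\infty$.

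The map sending $u$ to the ray of $u\eta_0$ is a diffeomorphism from $U$ onto the complement of a point in $S_X$. So the preimage of $Z$ contains a compact set $Q$ of positive measure. By Shah's theorem, there are $u_n\in Q$ and $\gamma_n\in\Gamma$ with $\gamma_nu_na_n\to\ell$. Write $u_n=k_na_{r_n}w_n$ by the Iwasawa decomposition, with $k_n\in K$ and with bounded $r_n\in\R$, $w_n\in N$. Then $k_n\eta_0\in Z$ and $a_{-n}w_na_n\to1$. Thus, we may take $s_n:=n+r_n$.
\end{proof}

\subsection*{Almost every class}
We now prove Theorem \ref{main3}. For a ball $B\subset X$, let $Z_B\subset S_X$ be the set of nef classes containing a closed positive current which vanishes on $B$. It is closed, by compactness of positive currents of bounded mass. The classes with a gap form a countable union of such sets, and a closed set of measure zero is nowhere dense. So it suffices to show that $Z_B$ has measure zero. Suppose not.

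Take $\ell$ as in Lemma \ref{lem:rational}. By surjectivity of the period map, there is a K3 surface $Y$ with a marking $H^2(Y,\Z)=\Lambda$ and period $\C\,\ell\omega$. Since $\ell\Pi$ is rational, $\rho(Y)=20$ and $Y$ is projective. Changing the sign of the marking if necessary, we may assume that $\ell\kappa$ is in the positive cone of $Y$. By Lemma \ref{lem:exist}, choose a K\"ahler class $\kappa_Y$ and a Liouvillian class $\eta_Y$ on $Y$ with $\kappa_Y^2=(\kappa_Y,\eta_Y)=1$. The group $H$ is transitive on the unit tangent bundle of its hyperbolic space. So after replacing $\ell$ by an element of $\ell H$, we have
$$
\ell\kappa=\kappa_Y,\qquad\ell\eta_0=\eta_Y.
$$

Apply Lemma \ref{lem:dense} to $Z_B$ and $\ell$. Choose closed positive currents $T_n$ in the classes $k_n\eta_0$ which vanish on $B$, and set
$$
\Theta_n:=e^{-s_n}\kappa+\sinh(s_n)\,T_n.
$$
The class $[\Theta_n]=k_na_{s_n}\kappa$ is K\"ahler on $X$, being the sum of a K\"ahler class and a nef class. Since $H$ fixes $\omega$, we have
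$$
\gamma_n\omega\to\ell\omega,\qquad\gamma_n[\Theta_n]\to\kappa_Y,\qquad e^{s_n}\gamma_n[T_n]\to\eta_Y.
$$
By the local Torelli theorem, for large $n$ the Kuranishi family of $Y$ has a fiber $Y_n$ with period $\C\,\gamma_n\omega$, and $Y_n$ tends to $Y$. The class $\gamma_n[\Theta_n]$ has type $(1,1)$ on $Y_n$. It is K\"ahler for large $n$, because this condition is open in families. So $\gamma_n$ is a Hodge isometry which sends a K\"ahler class to a K\"ahler class. By the global Torelli theorem (\cite[Chapter 7]{Hu16}), there is an isomorphism $g_n:X\to Y_n$ with $(g_n)_*=\gamma_n$.

We have $\Theta_n\le\kappa$ on $B$, so Theorem \ref{thm:normal} applies. Along a subsequence, the sets $g_n(B)$ contain a fixed nonempty open set. The closed positive currents $e^{s_n}(g_n)_*T_n$ vanish on this set, and their classes converge to $\eta_Y$. They have bounded mass, so a subsequence converges to a closed positive current on $Y$ in the class $\eta_Y$ which does not have full support. This contradicts Theorem \ref{main4} and completes the proof of Theorem \ref{main3}.

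\end{document}
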